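\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator\supp{supp}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\re{Re}
\DeclareMathOperator\im{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\vare}{\varepsilon}
\newcommand{\XX}{\mathbf{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pa}{\partial_\alpha}

\begin{document}
\title{Failure of vortex scattering in two dimensional ideal incompressible flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In [Physica D 179 (2003) 153--160], Iftimie, Lopes Filho and Nussenzveig Lopes proved that the absolute value of a compactly supported planar Euler vorticity, observed at the scale $x\sim t$, tends to a sum of Dirac masses, provided that it has a limit at all. We show that the limit need not exist. We construct a solution with bounded, compactly supported initial vorticity which converges locally, modulo rigid motions, to a translating vortex pair, while the heading of the pair winds infinitely many times. The limit points of its mean velocity fill an annulus, and the radius of the support divided by $t$ has no limit. Thus resolution into packets with definite velocities fails in the Yudovich class, even in this weak form. We also prove a confinement estimate valid for all bounded, compactly supported data of either sign, in the plane or outside an obstacle: the $\sqrt t$-neighborhood of the region swept by the vorticity up to time $t$ has area $\mathcal O(t^2/\log t)$. The construction rests on: (1) steering the pair by tiny vortices stored at its rear stagnation point and released one at a time; (2) Sobolev norms conserved by the linearized contour dynamics; and (3) a choice of the vorticity of each tiny vortex which keeps it out of resonance with the pair.
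\end{abstract}

\section{Introduction}

A planar ideal flow with bounded, compactly supported vorticity $\omega$ has bounded velocity, so the support of $\omega$ grows at most linearly in time. Linear growth does occur, since two vortices of opposite sign can travel together like a soliton. The problem of vortex scattering is to decide whether every flow eventually sorts itself into packets, each receding with a velocity of its own.

In 2003, D. Iftimie, M.C. Lopes Filho and H.J. Nussenzveig Lopes gave this problem a precise form, in terms of the rescaled vorticity
\begin{equation}\label{resc}
\widetilde\omega(x,t)=t^2|\omega(tx,t)|,
\end{equation}
which records the distribution of the mean velocities of the vortical particles. They proved in \cite{ILN03c} that, if $\widetilde\omega(\cdot,t)$ converges weakly as $t\to\infty$, then the limit is a discrete sum of Dirac masses. They had first obtained such a theorem for nonnegative vorticity in a half-plane \cite{ILN03b}, where they present it as an averaged analogue of the resolution of Korteweg--de Vries solutions into solitons. In both papers convergence is a hypothesis. As far as we know, it has been neither proved nor disproved since.

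Our main result, Theorem \ref{main}, is that the hypothesis can fail in the plane. Arbitrarily close in $L^1$ to a translating pair of patches there is a bounded, compactly supported vorticity for which $\widetilde\omega$ has a two-dimensional continuum of limit points. The pair keeps its shape and, asymptotically, its speed, but it never stops turning. Factoring out rotations does not restore convergence, because the radius of the support has no asymptotic growth rate either. Our second result, Theorem \ref{area}, shows that part of the scattering picture holds with no hypothesis. For every bounded, compactly supported initial vorticity, the points which have come within $\sqrt t$ of the support by time $t$ occupy an area $\mathcal O(t^2/\log t)$. Hence every limit point of $\widetilde\omega$ is supported on a set of Lebesgue measure zero.

These questions belong to the search for the natural scaling of ideal flow, as discussed in \cite{ILN07}. For vorticity of one sign in the plane, Marchioro \cite{Mar} confined the support to a radius $\mathcal O(t^{1/3})$. This was improved to $\mathcal O((t\log t)^{1/4})$ in \cite{ISG} and recently to $\mathcal O(t^{1/4})$ in \cite{CFW}; see \cite{FGL} for examples of large growth. Outside an obstacle, the bound $\mathcal O(t^{1/2})$ was proved in \cite{ILN07}. When the sign changes, the linear bound on the radius is sharp \cite{ISG}, and work on the scale $x\sim t$ has concentrated on flows near vortex pairs. We mention the stability theorems of \cite{BLL,CJY,AJY}, the solutions asymptotic to two pairs of \cite{DPMP} and the periodic solutions of \cite{FHM}. In those flows the pairs keep fixed directions.

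The mechanism of our example is simple. A pair whose total circulation is a small number $m$ moves along a circle of radius of order $1/m$. We take an exactly balanced pair and let it carry a tiny vortex of circulation $m_k$ at its rear stagnation point, up to a time $T_k$ of order $1/m_k$. Then the tiny vortex slips away along the unstable manifold. By that time the heading has turned through an angle which does not depend on $m_k$. We may therefore repeat the operation infinitely often, with a finite supply of circulation.

The difficulty is to keep all the patches intact. Each release excites waves of amplitude $m_k$ on the pair, and these must be followed for a time of order $1/m_k$. Moreover, the tiny vortices must have bounded vorticity, so they are sensitive to the strain of these waves. We solve for the pair backward from infinite time, and for each tiny vortex from an intermediate time, and we couple these problems by a fixed point argument. Several tools are borrowed. Solving backward from infinity is the usual way to construct multi-solitons, and it was used for vortex pairs in \cite{DPMP}. Pairs of patches were obtained from the implicit function theorem in \cite{HM}, and steady patches in a strain go back to \cite{MS}. The coercivity of the energy near a disk and the Hamiltonian form of the contour equation are classical, see \cite{WP,BHM}. We prove the versions that we need.

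Section 2 sets up the contour equation and its steady states, and Section 3 treats their linearization. In Section 4 we state the main theorem and deduce it from an existence result in a moving frame, which is proved in Section 5. Section 6 contains the confinement estimate and is independent of the construction.

\section{Preliminaries on nearly circular patches}

In this section we write the equations for a patch in an external field, and we construct the steady states used later. We identify $\R^2$ with $\C$, and put $x\cdot y=\re(\bar xy)$ and $x\times y=\im(\bar xy)$. The Euler equations read
\begin{equation}\label{euler}
\omega_t+\operatorname{div}(u\omega)=0,\qquad u=K[\omega],\qquad K[\omega](x)=\frac{i}{2\pi}\int\frac{\omega(y)}{\bar x-\bar y}\,dy .
\end{equation}
For data in $L^1\cap L^\infty$ there is a unique weak solution in that class, and it is transported by its flow \cite{Y}. We recall that $K[f]$ is log-Lipschitz, with constant $C(\|f\|_{L^1}+\|f\|_{L^\infty})$, and that
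\begin{equation}\label{BS}
\int\frac{|f(y)|}{|x-y|}\,dy\le C\|f\|_{L^1}^{1/2}\|f\|_{L^\infty}^{1/2},\qquad \int K[f]\,g=-\int K[g]\,f .
\end{equation}

Let $\|\cdot\|_s$ be the norm of $H^s(\R/2\pi\mathbb Z)$. Let $X^s$ be the space of real functions in $H^s$ whose Fourier modes $0,\pm1$ vanish, $\Pi$ the projection onto it, and $\XX^s=X^s\times X^s$. A map between Banach spaces will be called smooth if it is $C^3$ with bounded derivatives on the neighborhood considered.

For a small real function $\xi$, the curve $z(\alpha)=\sqrt{1+2\xi(\alpha)}\,e^{i\alpha}$ bounds a domain of area $\pi+\int\xi$ and first moment $\frac13\int(1+2\xi)^{3/2}e^{i\alpha}$. By the implicit function theorem, those $\xi$ for which the area is $\pi$ and the first moment is $0$ form a manifold, parametrized by small $\zeta\in X^2$:
\[
\xi(\zeta)=\zeta+c_1(\zeta)\cos\alpha+c_2(\zeta)\sin\alpha,\qquad c_j(\zeta)=O(\|\zeta\|_2^2).
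\]
We write $z_\zeta$ for the curve, $D_\zeta$ for the domain and $\langle\cdot\rangle_\zeta$ for the mean over $D_\zeta$. The tangent space of the manifold is
\begin{equation}\label{tangent}
\Bigl\{\chi:\ \int\chi\,d\alpha=0,\ \int z_\zeta\,\chi\,d\alpha=0\Bigr\},
\end{equation}
and on it $\Pi$ is the inverse of $E=D\xi(\zeta)$.

\begin{lemma}\label{self}
For every integer $s\ge2$, the map $\zeta\mapsto U(\zeta)=K[\one_{D_\zeta}]\circ z_\zeta$ is smooth from a neighborhood of $0$ in $X^s$ to $H^s$.
\end{lemma}

\begin{proof}
Write $z=z_\zeta=e^{i\alpha}+f$ and $\Delta f=(f(\alpha)-f(\alpha'))/(e^{i\alpha}-e^{i\alpha'})$. By Green's formula,
\[
U(\zeta)(\alpha)=-\frac1{2\pi}\int\bigl(\log|e^{i\alpha}-e^{i\alpha'}|+\re\log(1+\Delta f)\bigr)z'(\alpha')\,d\alpha' .
\]
Convolution with $\frac1{2\pi}\log|e^{i\alpha}-1|$ multiplies the mode $n\neq0$ by $-1/(2|n|)$, so the first term is a bounded linear function of $z\in H^s$. Expanding the second, we are led to the multilinear expressions
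\[
I_j=\frac1{2\pi}\int\Delta f_1\cdots\Delta f_j\;g'(\alpha')\,d\alpha' .
\]
If $f=e^{in\alpha}$, then $\Delta f$ is a sum of $|n|$ terms $\pm e^{i(n-1-l)\alpha+il\alpha'}$, with distinct $l$ and $|l|\le|n|$. Take $f_k=e^{in_k\alpha}$ and $g=e^{in_0\alpha}$, and suppose that $|n_1|$ is the largest of $|n_1|,\dots,|n_j|$. Then $I_j=c\,e^{iN\alpha}$, with $N=n_0+n_1+\dots+n_j-j$ and $|c|\le|n_0||n_2|\cdots|n_j|$. If $c\ne0$, then $n_1\neq0$ and $|n_0|\le j|n_1|$, so $|N|\le3j|n_1|$. Young's inequality and the bound $\sum|n||\hat f(n)|\le C\|f\|_2$ now give, for general arguments,
\[
\|I_j\|_s\le C^jj^{s+1}\|f_1\|_s\cdots\|f_j\|_s\|g\|_2 .
\]
Hence the series converges for small $\|f\|_s$ and defines an analytic map.
\end{proof}

For a vector field $v\in C^{12}(\overline B(0,2))$ put
\[
\cS(\zeta)=\Pi\bigl[U(\zeta)\times z_\zeta'\bigr],\qquad
\cT(\zeta)v=\Pi\bigl[(v(z_\zeta)-\langle v\rangle_\zeta)\times z_\zeta'\bigr].
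\]
Note that $\cT(\zeta)$ annihilates constant fields. Consider a patch $M\one_{q+rD_\zeta}$, where $M$ and $r$ are constants, and a divergence-free field $w$ which is smooth near it. The patch is transported by the sum of $w$ and its own velocity if
\begin{equation}\label{patch}
\dot q=\langle w(q+r\,\cdot)\rangle_\zeta,\qquad
\dot\zeta=M\cS(\zeta)+\cT(\zeta)\bigl[r^{-1}w(q+r\,\cdot)\bigr].
\end{equation}
Indeed, the curve $z$ moves with a field $v$ exactly when $\dot\xi=v(z)\times z'$. If $v$ is divergence-free and has mean zero over $D_\zeta$, then $v(z)\times z'$ lies in \eqref{tangent}, so nothing is lost in applying $\Pi$. Finally, the velocity of the patch itself has mean zero by \eqref{BS}. If only the second equation in \eqref{patch} holds, one must add to the transporting field the constant drift $\dot q-\langle w(q+r\,\cdot)\rangle_\zeta$.

Since $v\times z'=v\cdot z+|z|^{-2}(v\times z)\,\xi'$, Lemma \ref{self} shows that
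\begin{equation}\label{struct}
M\cS(\zeta)+\cT(\zeta)v=\Pi(b\,\pa\zeta)+c,
\end{equation}
where $b,c\in H^s$ are smooth functions of $\zeta\in X^s$ for $2\le s\le8$, and are affine in $v$. For a quasilinear transport equation of this form, the usual iteration is bounded in $H^3$ and contracts in $H^2$. It yields local existence in $X^3$ in both directions of time, uniqueness, and continuous dependence in $X^2$. The solution continues as long as it stays small in $X^3$.

We turn to the pair. For small $\vare>0$, $\zeta=(\zeta_+,\zeta_-)$ and $1/2\le\ell\le2$, let
\[
\omega_{\zeta,\ell}=2\vare^{-2}\bigl(\one_{i\ell+\vare D_{\zeta_+}}-\one_{-i\ell+\vare D_{\zeta_-}}\bigr).
\]
We call its two patches the cores. Their circulations are $\pm2\pi$. By \eqref{BS}, the field $K[\omega_{\zeta,\ell}]$ has the same mean $V(\zeta,\ell)$ over both cores. In the absence of other vorticity the shapes obey $\dot\zeta=F(\zeta,\ell)$, where
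\[
F_\pm(\zeta,\ell)=\pm2\vare^{-2}\Bigl(\cS(\zeta_\pm)-\cT(\zeta_\pm)\bigl[K[\one_{D_{\zeta_\mp}}](\cdot\pm2i\ell/\vare)\bigr]\Bigr).
\]
The field in brackets is a smooth function of $\vare/\ell$ which vanishes at $0$. Also $\cS(0)=0$, and Kelvin's formula, recovered in \eqref{lin} below, reads
\begin{equation}\label{kelvin}
D\cS(0)=-\pa A_0,\qquad A_0e^{in\alpha}=\Bigl(\frac12-\frac1{2|n|}\Bigr)e^{in\alpha}.
\end{equation}
Thus $D\cS(0):X^{s+1}\to X^s$ is an isomorphism. For small $\vare$, the implicit function theorem gives a unique small zero $\zeta_*(\ell)\in\XX^8$ of $F(\cdot,\ell)$. It is smooth in $\ell$ and of size $O(\vare)$. Put
\[
\zeta_*=\zeta_*(1),\qquad\omega_*=\omega_{\zeta_*,1},\qquad V=V(\zeta_*,1),\qquad w_*=K[\omega_*]-V .
\]
Then $\omega_*(x-Vt)$ solves \eqref{euler}. By uniqueness $\omega_*(\bar y)=-\omega_*(y)$, so $V$ is real and $w_*(\bar y)=\overline{w_*(y)}$. As $\vare\to0$, $V\to1/2$.

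\begin{lemma}\label{stag}
For small $\vare$, the field $w_*$ has a real zero $p$ close to $-\sqrt3$, and $Dw_*(p)$ is the map $\Lambda y=\lambda\bar y$, with $\lambda>0$. For every $\kappa>0$ there is $c_\kappa\in(0,1/2)$ such that
\[
\re w_*\le-2c_\kappa\quad\text{and}\quad|w_*|\le3/2\qquad\text{on }\{\re y\le p-\kappa/2\}.
\]
\end{lemma}

\begin{proof}
On $\{\re y\le-1\}$ the function $\overline{w_*}$ is holomorphic and real on the axis. As $\vare\to0$ it converges uniformly, with all derivatives, to $2/(y^2+1)-1/2$. The limit vanishes at $-\sqrt3$, with derivative $\sqrt3/4$, and this gives $p$ and $\lambda$. The limit has modulus at most $1$ for $\re y\le-\sqrt3$, and at $y=-\sqrt3+is$ its real part is
\[
-\frac{8s^2+s^4}{2(16+4s^2+s^4)} .
\]
The function $s\mapsto\re w_*(p+is)$ is even and vanishes at $0$, so it too is negative for $s\ne0$ when $\vare$ is small. Since $\re w_*$ is harmonic and tends to $-V$ at infinity, the maximum principle concludes the proof.
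\end{proof}

Finally we place a small patch at $p$. The fields $v_r(y)=r^{-1}w_*(p+ry)$, for $0<r\le1/10$, are bounded in $C^{12}(\overline B(0,2))$. If $M_0$ is large and $M\ge M_0$, then \eqref{kelvin} and the implicit function theorem give a solution $\zeta^{M,r}\in X^8$ of
\[
M\cS(\zeta)+\cT(\zeta)v_r=0 .
\]
It is $O(1/M)$ and Lipschitz in $1/M$, uniformly in $r$.

\section{Conserved norms and nonresonance}

This section concerns two linear operators: $L_*=D_\zeta F(\zeta_*,1)$, and the derivative $L^{M,r}$ of $M\cS(\zeta)+\cT(\zeta)v_r$ at $\zeta^{M,r}$. We fix $\vare$ small, and then $M_0$ large, so that the following two lemmas hold. Constants are uniform in $r$ and in $M\in[M_0,2M_0]$. For $L_*$ the spaces are $\XX^s$, and products are taken componentwise.

\begin{lemma}\label{energy}
Let $L=L_*$ or $L=L^{M,r}$. Then $L:X^{s+1}\to X^s$ is an isomorphism for $0\le s\le4$, and $L$ is skew-adjoint for a scalar product $Q$ on $X^0$ equivalent to that of $L^2$. In particular, $\|\eta\|_{L,s}=Q(L^s\eta,L^s\eta)^{1/2}$ is equivalent to $\|\eta\|_s$. If $s\in\{2,3\}$ and $\dot\eta=L\eta+\Pi(b\,\pa\eta)+f$, then
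\begin{equation}\label{enest}
\Bigl|\frac d{dt}\|\eta\|_{L,s}\Bigr|\le C\bigl(\|b\|_3\|\eta\|_s+\|f\|_s\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Consider first $L^{M,r}$. Before projection, the equation is $\dot\xi=-M\pa[\Psi(z)]$, where $i\nabla\Psi=K[\one_{D_\zeta}]+M^{-1}(v_r-\langle v_r\rangle_\zeta)$. Differentiating at the steady state, we find
\begin{equation}\label{lin}
\begin{gathered}
EL\eta=-M\pa\bigl(AE\eta+l_\eta(z)\bigr),\\
A\chi=a\chi+\frac1{2\pi}\int\log|z(\alpha)-z(\alpha')|\,\chi(\alpha')\,d\alpha' .
\end{gathered}
\end{equation}
Here $a=|z|^{-2}z\cdot\nabla\Psi(z)$, which is $\frac12+O(1/M)$ in $H^8$. The real linear function $l_\eta$ comes from the variation of the mean, and its coefficients are $O(\|\eta\|_0/M)$.

For $L_*$ the same formula holds in each component, with $M=\pm2\vare^{-2}$ and with errors $O(\vare)$, after adding to $(A\chi)_\pm$ the term
\[
-\frac1{2\pi}\int\log\Bigl|1\pm\frac{\vare}{2i}\bigl(z_\pm(\alpha)-z_\mp(\alpha')\bigr)\Bigr|\,\chi_\mp(\alpha')\,d\alpha' .
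\]

In both cases $A$ is symmetric. It differs from $A_0$ by a small multiplier and an integral operator whose kernel is small in $C^5$. The operator $E-I$ has finite rank and is small from $L^2$ to $H^8$. Comparison with \eqref{kelvin} shows that $L$ is an isomorphism, and that $Q(\eta,\eta)=\int E\eta\cdot AE\eta$ is equivalent to $\|\eta\|_0^2$.

Put $g=AE\eta+l_\eta(z)$. Since $EL\eta$ lies in \eqref{tangent}, it is orthogonal to $l_\eta(z)$. Therefore each component contributes $-M\int g\,\pa g=0$ to $Q(\eta,L\eta)$. Being skew-symmetric and onto, $L$ is skew-adjoint.

By \eqref{lin}, $L=-Ma\,\pa$ plus an operator bounded on $H^j$ for $0\le j\le4$. Thus $L^s-(-Ma)^s\pa^s$ maps $X^{s-1}$ to $L^2$ and $X^s$ to $H^1$. With $\chi=L^s\eta$, the Leibniz rule gives
\[
\|L^s\Pi(b\,\pa\eta)-b\,\pa\chi\|_0\le C\|b\|_3\|\eta\|_s .
\]
Moreover $Q(\chi,\chi_1)=\int(a\chi+G\chi)\chi_1$, with $G:X^0\to H^1$ bounded, and
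\[
\int(a\chi+G\chi)\,b\,\pa\chi=-\frac12\int\pa(ab)\chi^2-\int\pa(b\,G\chi)\chi=O(\|b\|_3\|\chi\|_0^2).
\]
The term $L\eta$ does not contribute to the derivative of the norm. This proves \eqref{enest}, the computation being justified by mollification.
\end{proof}

The next lemma will allow us to remove the waves of the pair from the equations of a small patch.

\begin{lemma}\label{nonres}
{\rm(a)} For every bounded $B:\XX^0\to\R^2$ there is $Y:\XX^0\to\R^2$ with $YL_*-\Lambda Y=B$ and $\|Y\|\le C\|B\|$.

{\rm(b)} For every $r$ there is $M=M(r)\in[M_0,2M_0]$ with the following property. For every Hilbert--Schmidt operator $B:\XX^0\to X^4$ there is $Y:\XX^2\to X^4$ with $YL_*-L^{M,r}Y=B$ on $\XX^3$ and $\|Y\|\le C\|B\|_{HS}$.
\end{lemma}

\begin{proof}
We complexify the spaces. Let $(e_n)_{n\ge1}$ be a $Q$-orthonormal basis with $L_*e_n=i\mu_ne_n$ and $|\mu_n|$ nondecreasing. For (a), take $Ye_n=(i\mu_n-\Lambda)^{-1}Be_n$. These resolvents are uniformly bounded, because the eigenvalues of $\Lambda$ are $\pm\lambda$.

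Let $\nu_1(M)\le\nu_2(M)\le\dots$ be the moduli of the eigenvalues of $L^{M,r}$. The numbers $\mu_n^2$ and $\nu_j^2$ are the min-max values of the respective quotients $Q(L\eta,L\eta)/Q(\eta,\eta)$. Hence $|\mu_n|\asymp n$ and $\nu_j\asymp Mj$. By \eqref{lin}, both $Q$ and $M^{-1}L^{M,r}:X^1\to X^0$ are Lipschitz in $1/M$. The min-max principle then shows that $\log(\nu_j(M)/M)$ is Lipschitz in $1/M$, with a constant independent of $j$, $r$ and $M_0$. For $M_0$ large it follows that
\[
\frac{d\nu_j}{dM}\ge\frac{\nu_j}{2M}\ge cj\qquad\text{almost everywhere}.
\]
Let $\tau>0$ be small. The set of $M\in[M_0,2M_0]$ for which $|\nu_j(M)-|\mu_n||<\tau n^{-2}$ is empty unless $j\asymp n$, and then its measure is at most $C\tau n^{-3}$. The union over $j$ and $n$ has measure at most $C\tau$. We fix $\tau$ so that this is less than $M_0$, and we take $M(r)$ outside the union.

The operator $(i\mu_n-L^{M,r})^{-1}$ now has norm at most $n^2/\tau$ for $\|\cdot\|_{L,4}$. Put $Ye_n=(i\mu_n-L^{M,r})^{-1}Be_n$. For $\eta=\sum\eta_ne_n$ we get
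\[
\|Y\eta\|_4\le C\sum n^2|\eta_n|\,\|Be_n\|_4\le C\|\eta\|_2\|B\|_{HS}.
\]
In both parts $Y$ is the only solution of its equation, so it is real when $B$ is real.
\end{proof}

\section{A vortex pair with no asymptotic velocity}

We can now state the main result. Recall that $\omega_*$ is the pair of Section 2, that $V>0$ is its speed, and that $\widetilde\omega$ was defined in \eqref{resc}. Let $R(t)=\max\{|x|:x\in\supp\omega(\cdot,t)\}$.

\begin{theorem}\label{main}
Let $\gamma>0$ be sufficiently small. There are bounded, compactly supported initial vorticities, arbitrarily close to $\omega_*$ in $L^1$, for which the solution of \eqref{euler} has the following properties. For some functions $Z(t)\in\C$ and $\vartheta(t)\in\R$, constants $\vartheta_*$ and $m>0$, and times $T_k$ with $T_{k+1}/T_k\to\infty$, we have, as $t\to\infty$:
\begin{enumerate}
\item[\rm(i)] $\omega(Z(t)+e^{i\vartheta(t)}\,\cdot\,,t)\to\omega_*$ in $L^1_{\rm loc}$;
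\item[\rm(ii)] $\dot Z=Ve^{i\vartheta}+o(1)$ and $\vartheta(t)=\vartheta_*+\gamma\sum_{k\ge1}\min\{1,t/T_k\}+o(1)$;
\item[\rm(iii)] $\widetilde\omega(\cdot,t)-4\pi\delta_{Z(t)/t}\rightharpoonup m\delta_0$ and $R(t)=|Z(t)|+O(1)$.
\end{enumerate}
In particular, $\widetilde\omega(\cdot,t)$ has no weak limit, and
\[
\liminf_{t\to\infty}\frac{R(t)}t=V'<V=\limsup_{t\to\infty}\frac{R(t)}t .
\]
If $\gamma/\pi$ is irrational, the weak limit points of $\widetilde\omega(\cdot,t)$ are exactly the measures $m\delta_0+4\pi\delta_v$ with $V'\le|v|\le V$.
\end{theorem}

We work in a frame attached to the pair, and look for a solution of the form
\begin{equation}\label{ansatz}
\omega(Z+e^{i\vartheta}y,t)=\omega_{\zeta(t),\ell(t)}(y)+\beta(y,t),\qquad\dot Z=e^{i\vartheta}W,\qquad\dot\vartheta=\Omega,
\end{equation}
with $\beta$ supported in $\{\re y\le-1\}$. Let $h=K[\beta]$, and let $h_\pm$ be its means over the cores. We define
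\begin{equation}\label{frame}
\begin{gathered}
J=\frac1{4\pi}\int K[\omega_{\zeta,\ell}]\,\beta\,dy,\qquad\Omega=\frac{\re J}{\ell},\qquad W=V(\zeta,\ell)+\frac{h_++h_-}2,\\
w=K[\omega_{\zeta,\ell}]+h-W-i\Omega y .
\end{gathered}
\end{equation}
Then \eqref{ansatz} solves \eqref{euler} if $\omega_{\zeta,\ell}$ and $\beta$ are transported by $w$. By \eqref{BS} we have $h_+-h_-=-2J$, so the means of $w$ over the cores are $\mp i\im J$. In view of \eqref{patch}, the cores are transported by $w$ if
\begin{equation}\label{cores}
\begin{gathered}
\dot\ell=-\im J,\qquad\dot\zeta_\pm=F_\pm(\zeta,\ell)+\cT(\zeta_\pm)v_\pm,\\
v_\pm(y)=\vare^{-1}\bigl(h(\pm i\ell+\vare y)-h(\pm i\ell)\bigr)-i\Omega y .
\end{gathered}
\end{equation}

\begin{proposition}\label{exist}
Let $\theta>0$ be small and let $T_0$ be large in terms of $\theta$. There are times $T_k\ge T_{k-1}^2$, $k\ge1$, and a solution of \eqref{frame}--\eqref{cores} on $[T_0,\infty)$ in which $\beta=\sum_{k\ge1}\beta_k$, each $\beta_k$ is a patch transported by $w$, and the following hold.
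\begin{enumerate}
\item[\rm(a)] $\beta_k\ge0$, $\beta\le2M_0$, and $\int\beta_k=m_k=\theta/T_k$.
\item[\rm(b)] For $t\le T_k$, $\supp\beta_k\subset B(p,1/2)$. For $t\ge T_k$, we have $\re y\le p-c(t-T_k)$ and $|y|\le3+2(t-T_k)$ on $\supp\beta_k$.
\item[\rm(c)] $\|\zeta-\zeta_*\|_3+|\ell-1|+|W-V|\le C/t$, and $\Omega-\frac V{4\pi}\sum_{T_k>t}m_k$ is integrable on $[T_0,\infty)$.
\end{enumerate}
The constants $c,C>0$ do not depend on $k$ or $T_0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\theta=4\pi\gamma/V$ and define $\omega$ by \eqref{ansatz}, with $Z(T_0)=0$ and $\vartheta(T_0)=0$. This is a weak solution with bounded, compactly supported vorticity, so it is the Yudovich solution. Its distance to $\omega_*$ in $L^1$ at time $T_0$ is $O(1/T_0)$. The assertions of the theorem are unaffected by a translation of time, so we keep $T_0$ as the initial time.

Properties (a)--(c) give (i). They also give (ii), because
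\[
\frac V{4\pi}\int_0^t\sum_{T_k>s}m_k\,ds=\gamma\sum_k\min\{1,t/T_k\}.
\]
Let $\Gamma(s)=s^{-1}\int_0^se^{i\gamma\min\{1,s'\}}\,ds'$, extended continuously to $[0,\infty]$. Integrating (ii) we obtain
\begin{equation}\label{Zt}
\frac{Z(t)}t=Ve^{i(\vartheta_*+(k-1)\gamma)}\,\Gamma(t/T_k)+o(1),\qquad\sqrt{T_{k-1}T_k}\le t\le\sqrt{T_kT_{k+1}} .
\end{equation}

We next prove (iii). Let $\omega_k$ be the vorticity $\beta_1+\dots+\beta_k$ written in the variable $x$, and let $I_k=\int|x|^2\omega_k\,dx$. By antisymmetry, $K[\omega_k]$ does not contribute to $\dot I_k$. By (b) and \eqref{BS}, the rest of the velocity is at most $C\sqrt{m_{k+1}}+o(1)$ on $\supp\omega_k$. The Cauchy--Schwarz inequality gives $\limsup\sqrt{I_k}/t\le C\sqrt{m_{k+1}}$. Since $I_k$ increases with $k$, it follows that $I_k=o(t^2)$ for every $k$. This is the first part of (iii), with $m=\sum m_k$.

By \eqref{Zt}, the angle between $Z$ and $\dot Z$ is at most $\gamma+o(1)$, so $|Z|$ eventually increases at a rate at least $V/2$. By (b) there is a time $t_1$, independent of $k$, such that the particles of $\beta_k$ stay within a fixed distance of $Z$ until $T_k+t_1$, and afterwards have speed $|u|\le V/4$. Here we use that $|h|\le C\sqrt m$ is small. Hence $R(t)=|Z(t)|+O(1)$.

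Finally, $|\Gamma(0)|=1$, $|\Gamma|\le1$, and $|\Gamma(1)|=\frac2\gamma\sin\frac\gamma2<1$. The remaining assertions follow from (iii) and \eqref{Zt}, with $V'=V\min|\Gamma|$.
\end{proof}

\section{Construction of the solution}

This section is devoted to Proposition \ref{exist}. The constants $C$, and those implied by $O(\cdot)$, depend only on $\vare$ and $M_0$. We choose $\kappa>0$ small, then $\theta$ small in terms of $\kappa$, and then $T_0$ large in terms of both. For $k\ge1$ we define recursively
\begin{gather*}
\tau_{k-1}=1/\exp\exp\exp(T_{k-1}^2),\qquad r_k=\tau_{k-1}^{20},\qquad M_k=M(r_k),\\
m_k=\pi M_kr_k^2,\qquad T_k=\theta/m_k,\qquad S_k=2T_{k-1},
\end{gather*}
where $M(r)$ comes from Lemma \ref{nonres}. Inequalities which hold merely because $T_0$ is large and $T_k$ is enormous compared with $T_{k-1}$ will be used without comment. We need the weights
\begin{gather*}
\rho=\theta^{3/4}/t,\qquad\bar\rho=\theta^{2/3}/t,\qquad f_k=\min\{1,e^{\lambda(T_{k-1}-t)/2}\},\\
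g_k=e^{\lambda(t-T_k)/2},\qquad\sigma_k=\theta^{1/2}/t+2\kappa g_k .
\end{gather*}
Each of them satisfies $\int_{T_0}^\infty e^{-\lambda|t-s|}g(s)\,ds\le Cg(t)$.

The $k$-th small vortex passes through three stages. Up to time $S_k$ it follows a particle trajectory near $p$, and its shape does not matter. On $[S_k,T_k]$ it is the largest vortex left near $p$, and we control its shape. After $T_k$ it is swept away.

Let $\cK$ be the set of sequences $(\beta_k,n_k)_{k\ge1}$, where $\beta_k=\beta_k(y,t)$ is defined for $t\ge T_0$ and $n_k:[T_0,T_k]\to\C$ is measurable, which satisfy the following conditions.
\begin{enumerate}
\item[(K1)] $0\le\beta_k\le2M_0$ and $\int\beta_k\,dy=m_k$. For every $1$-Lipschitz $\varphi$, the function $t\mapsto\int\varphi\beta_k\,dy$ is $3m_k$-Lipschitz.
\item[(K2)] On $[T_0,S_k]$, $\supp\beta_k\subset\overline B(p,\kappa/2)$.
\item[(K3)] On $[S_k,T_k]$, $\supp\beta_k\subset\overline B(p,\sigma_k+2r_k)$ and $|\int(y-p)\beta_k\,dy|\le m_k\sigma_k$.
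\item[(K4)] For $t\ge T_k$, we have $\re y\le p-\kappa/2-c_\kappa(t-T_k)$ and $|y|\le3+2(t-T_k)$ on $\supp\beta_k$.
\item[(K5)] $|n_k|\le\kappa^{3/2}f_k+\bar\rho$ on $[T_0,S_k]$, and $|n_k|\le\kappa^{3/2}g_k+\theta/t^2$ on $[S_k,T_k]$.
\end{enumerate}
The function $n_k$ stands for the nonlinear terms in the equation for the position of the $k$-th vortex. We give each $\beta_k$ the topology of weak convergence in $L^2$, locally uniformly in time, and each $n_k$ the weak-$*$ topology of $L^\infty$. In the product topology $\cK$ is convex and metrizable, and it is compact by the Arzel\`a--Ascoli theorem. It is not empty: take $n_k=0$ and a disk of radius $r_k$, centered at $p-\kappa g_k$ until $T_k$ and at $p-\kappa-(t-T_k)$ afterwards.

We shall define a continuous map of $\cK$ into itself. Fix an element of $\cK$, and put $\beta=\sum\beta_k$ and
\[
d(t)=\sum_{T_k>t}m_k,\qquad\cE(t)=\rho^2+\sum_km_ke_k(t),
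\]
where $e_k$ equals $1$ on $[T_0,S_k)$, $\sigma_k$ on $[S_k,T_k)$, and $(1+c_\kappa(t-T_k))^{-2}$ on $[T_k,\infty)$.

\begin{lemma}\label{mass}
We have
\begin{equation}\label{small}
d+\cE+\int_t^\infty\cE\,ds+\int|y|^{-1}\beta\,dy\le\theta^{1/8}\rho .
\end{equation}
Let $\Phi$ be a function on $\{\re y\le-1\}$, with values in a Banach space, whose derivatives of order $0,1,2$ are $O(|y|^{-2})$. Then
\begin{equation}\label{taylor}
\int\Phi\,\beta_k\,dy=m_k\one_{t<T_k}\Phi(p)+O(m_ke_k).
\end{equation}
\end{lemma}

\begin{proof}
For $t<S_k$ and for $t\ge T_k$, \eqref{taylor} follows at once from (K2) and (K4). In between it follows from (K3) and Taylor's formula, since $r_k^2\le m_k\le\sigma_k$ there.

For \eqref{small} it suffices to bound the left side by $C_\kappa\theta/t$, with $C_\kappa$ depending also on $\kappa$. The terms in $\rho^2$ obey this bound. An index with $T_k\le t$ contributes at most $C_\kappa m_k/(1+t-T_k)$. For the last such index this is at most $C_\kappa m_kT_k/t=C_\kappa\theta/t$, and for the others it is at most $C_\kappa m_k/t$. An index with $T_k>t$ contributes at most
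\[
C_\kappa m_k\bigl(1+\log(T_k/t)+S_k\one_{t<S_k}\bigr).
\]
This is at most $C_\kappa\theta/t$ for the first such index, and at most $2^{-k}\theta/t$ for the others.
\end{proof}

We first determine the motion of the pair in the presence of the given $\beta$.

\begin{lemma}\label{pair}
The system \eqref{frame}--\eqref{cores} has a unique solution on $[T_0,\infty)$ for which $\eta=\zeta-\zeta_*(\ell)$ satisfies
\begin{equation}\label{boot}
\|\eta\|_3+|\ell-1|\le\rho .
\end{equation}
It depends continuously on the element of $\cK$, in $\XX^2\times\R$ and locally uniformly in time. There is a fixed $\eta_*\in\XX^4$ such that, away from the times $T_k$, the function $\tilde\eta=\eta+d\eta_*$ satisfies
\begin{equation}\label{wave}
\|\dot{\tilde\eta}-L_*\tilde\eta\|_2+|\dot\ell|+\Bigl|\Omega-\frac{Vd}{4\pi}\Bigr|\le C\cE .
\end{equation}
\end{lemma}

\begin{proof}
The quantities $J$ and $v_\pm$ have the form $\int\Phi(y;\zeta,\ell)\beta\,dy$, where $\Phi$ is smooth in $(\zeta,\ell)$ and decays as in Lemma \ref{mass}. For $J$ the decay holds because $\omega_{\zeta,\ell}$ has integral zero. For $v_\pm$ it holds because, apart from $\Omega$, only differences of $h$ occur.

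Suppose that \eqref{boot} holds on an interval. Since $K[\omega_*](p)=V$, \eqref{taylor} gives
\[
J=\frac{Vd}{4\pi}+O(\cE).
\]
The leading term is real. Hence $\dot\ell=O(\cE)$ and $\Omega=Vd/(4\pi)+O(\cE)$. Similarly, $v_\pm$ equals $d$ times a fixed field, up to $O(\cE)$. We now expand \eqref{cores}, using \eqref{struct} and $F(\zeta_*(\ell),\ell)=0$. For a fixed $G_*\in\XX^4$ we get
\[
\dot\eta=L_*\eta+dG_*+\Pi(b\,\pa\eta)+f,\qquad\|b\|_3\le C\rho,\quad\|f\|_3\le C\cE .
\]
Take $\eta_*=L_*^{-1}G_*$. Then $\tilde\eta$ satisfies an equation of the same form without the term $dG_*$, and it jumps by $O(m_k)$ at $T_k$. This proves \eqref{wave}.

For existence, solve backward from $\eta(T)=0$, $\ell(T)=1$. As long as \eqref{boot} holds on $[t,T]$, \eqref{enest} and \eqref{small} give
\[
\|\eta(t)\|_3+|\ell(t)-1|\le Cd(t)+C\int_t^\infty\cE\,ds\le C\theta^{1/8}\rho(t)\le\rho(t)/2 .
\]
So the solution extends to $[T_0,T]$ and satisfies \eqref{boot}. These solutions are bounded in $\XX^3$ and equicontinuous in $\XX^2$, and we pass to a limit as $T\to\infty$.

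Given two solutions satisfying \eqref{boot}, let $D=\|\eta^1-\eta^2\|_{L_*,2}+|\ell^1-\ell^2|$. We subtract the equations. Apart from $L_*(\eta^1-\eta^2)$ and a transport term with coefficient $O(\rho)$ in $H^3$, all terms are $O(\rho D)$ in $H^2$. By \eqref{enest}, $|\dot D|\le C\rho D$. Therefore
\[
D(t)\le(T/t)^{C\theta^{3/4}}D(T)\to0\qquad\text{as }T\to\infty,
\]
since $D(T)=O(1/T)$. This proves uniqueness. Continuous dependence follows from uniqueness and the compactness just used.
\end{proof}

The field $w$ is now defined by \eqref{frame}. By \eqref{small}, \eqref{boot} and \eqref{BS},
\begin{equation}\label{wbd}
|W-V|\le C\rho,\qquad|w-w_*|\le C\rho|y|+|h|\ \text{ on }\{\re y\le-1\},\qquad|K[\beta_k]|\le Cr_k .
\end{equation}
At this stage the $\beta_k$ may overlap. However, the fields $K[\beta_k]$ are uniformly log-Lipschitz, and for small $s$ at most $\log\log(1/s)$ of the $r_k$ exceed $s$. So $w$ has the Osgood modulus of continuity $Cs\log(1/s)\log\log(1/s)$, and it has a unique area-preserving flow. We shall use the following consequence.
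\begin{enumerate}
\item[$(*)$] Suppose that two curves satisfy $|\dot y_1-\dot y_2|\le|w(y_1)-w(y_2)|+\tau_k$ on an interval of length at most $2T_k$, and that $|y_1-y_2|\le\tau_k$ at some time. Then $|y_1-y_2|\le\kappa/4$ on the whole interval.
\end{enumerate}
Indeed, $\log\log\log(1/(|y_1-y_2|+\tau_k))$ is at least $T_k^2-1$ at that time, and its derivative is $O(1)$ while the distance is small.

On $[S_k,T_k]$ the smaller vortices might come very close to the $k$-th. We therefore mollify their field, and check at the end that this has changed nothing. Let $\varphi_k$ be a radial mollifier at scale $\tau_k$, supported in $B(0,\tau_k)$, and put
\[
w_k=w-\sum_{j\ge k}K[\beta_j]+\sum_{j>k}K[\beta_j]*\varphi_k,\qquad\phi=w_k-w_* .
\]
Let $\cH=H^{20}(B(p,1/2))$. We claim that, for $S_k\le t<T_k$,
\begin{equation}\label{phi}
\phi=B\tilde\eta+(\ell-1)\phi_1+d\,\phi_2+O(\cE)\qquad\text{in }\cH,
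\end{equation}
where $\phi_1,\phi_2\in\cH$ and the Hilbert--Schmidt operator $B:\XX^0\to\cH$ are fixed. In particular $\|\phi\|_{\cH}\le C\rho$.

To see this we go through the terms of \eqref{frame}. The field $K[\omega_{\zeta,\ell}]-V(\zeta,\ell)$ is a smooth function of $(\zeta,\ell)$ with values in $\cH$. Its derivative $B$ in $\zeta$ is an integral operator with bounded $\cH$-valued kernel. The term $\Omega$ is given by \eqref{wave}, and the contributions of the $\beta_j$ with $j\ge k$ to $h_\pm$ are given by the Taylor expansion behind \eqref{taylor}. A vortex $\beta_j$ with $j<k$ is far away, and enters only through the difference $h-(h_++h_-)/2$, so it contributes $O(m_je_j)$. Finally, the mollified terms are $O(m_{k+1}\tau_k^{-21})=O(\rho^2)$.

We can now define the position and the shape of the $k$-th vortex. Write $\zeta_k^*=\zeta^{M_k,r_k}$, $L_k=L^{M_k,r_k}$, and
\[
a_k=\langle w_*(p+r_k\,\cdot)\rangle_{\zeta_k^*}=O(r_k^2).
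\]
Let $q_k=p+x$, where $x$ solves the linear boundary value problem
\begin{equation}\label{centre}
\dot x=\Lambda x+n_k+\one_{t\ge S_k}\bigl(\phi(p,t)+a_k\bigr),\qquad\im x(T_0)=0,\quad\re x(T_k)=-\kappa .
\end{equation}
We integrate the imaginary part forward and the real part backward. This bounds $|x+\kappa e^{\lambda(t-T_k)}|$ by the convolution of $e^{-\lambda|t|}$ with the modulus of the forcing. By (K5),
\begin{equation}\label{xbd}
\begin{aligned}
|x|&\le C\kappa^{3/2}f_k+C\bar\rho\le\kappa/4&&\text{on }[T_0,S_k],\\
|x|&\le2\kappa g_k+C\bar\rho\le\sigma_k&&\text{on }[S_k,T_k].
\end{aligned}
\end{equation}
Define $T_k'\in(T_k/2,T_k)$ by $\kappa g_k(T_k')=\bar\rho(T_k)$. Let $\zeta_k$ solve
\begin{equation}\label{shape}
\begin{gathered}
\dot\zeta_k=M_k\cS(\zeta_k)+\cT(\zeta_k)v,\qquad\zeta_k(T_k')=\zeta_k^*,\\
v(y)=r_k^{-1}\bigl(w_k(q_k+r_ky)-w_k(q_k)\bigr).
\end{gathered}
\end{equation}

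\begin{lemma}\label{intact}
The solution of \eqref{shape} exists on $[S_k,T_k]$, and $\|\zeta_k-\zeta_k^*\|_3\le C(\bar\rho+\kappa g_k)$.
\end{lemma}

\begin{proof}
Put $\chi=\zeta_k-\zeta_k^*$ and $N=\|\chi\|_3+|x|+\rho$. We have
\[
(v-v_{r_k})(y)=\int_0^1\bigl[Dw_k(q_k+sr_ky)-Dw_*(p+sr_ky)\bigr]y\,ds .
\]
In $C^{12}$ this is a linear function of $(x,\phi)\in\R^2\times\cH$, bounded uniformly in $k$, plus $O(N^2)$. By \eqref{struct} we obtain
\begin{equation}\label{chi}
\dot\chi=L_k\chi+P(x,\phi)+\Pi(b\,\pa\chi)+O(N^2),\qquad\|b\|_3\le CN,
\end{equation}
where $P:\R^2\times\cH\to X^4$ is linear and uniformly bounded, and the error is measured in $H^3$.

On $[T_k',T_k]$ we have $|x|+\rho\le C\kappa g_k$. As long as $\|\chi\|_3\le\kappa^{1/2}g_k$, \eqref{enest} bounds the derivative of $\|\chi\|_{L_k,3}$ by $C\kappa g_k$. Hence $\|\chi\|_3\le C\kappa g_k$, and by continuity this holds up to $T_k$.

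On $[S_k,T_k']$ we have $|x|\le C\bar\rho$, but the integral of $P(x,\phi)$ is too large for the same argument. We remove its oscillating part and its slowly varying part. Let $\mathbf s=(\ell-1,d,a_k)$. On $(S_k,T_k)$ we have $|\mathbf s|\le C\rho$ and $|\dot{\mathbf s}|\le C\cE$. By \eqref{centre} and \eqref{phi},
\[
\dot x=\Lambda x+B_0\tilde\eta+P_0\mathbf s+O(\cE+|n_k|),
\]
with bounded linear maps $B_0,P_0$. Let $Y_0$ be given by Lemma \ref{nonres}(a) for $B_0$, and put
\[
\tilde x=x-Y_0\tilde\eta+\Lambda^{-1}P_0\mathbf s .
\]
By \eqref{wave}, $\dot{\tilde x}=\Lambda\tilde x+O(\cE+|n_k|)$. Using (K5), and \eqref{xbd} at the two endpoints, we get
\[
|\tilde x(t)|\le C\bar\rho(S_k)e^{\lambda(S_k-t)}+C\kappa g_k(t)+C\int_{S_k}^{T_k}e^{-\lambda|t-s|}\bigl(\cE(s)+\theta s^{-2}\bigr)ds .
\]
We integrate this over $[t,T_k']$. The first two terms give at most $C\bar\rho(t)$, the second by the choice of $T_k'$. By Fubini's theorem and \eqref{small}, the third gives at most $C\int_\R e^{-\lambda|s|}\rho(\max\{t-s,S_k\})\,ds\le C\rho(t)$. Thus
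\begin{equation}\label{xint}
\int_t^{T_k'}|\tilde x|\,ds\le C\bar\rho(t).
\end{equation}

By \eqref{phi} and the definition of $\tilde x$,
\[
P(x,\phi)=B_1\tilde\eta+P_1\mathbf s+O(|\tilde x|+\cE)\qquad\text{in }X^4,
\]
where $P_1$ and the Hilbert--Schmidt norm of $B_1:\XX^0\to X^4$ are uniformly bounded. Let $Y_1$ be given by Lemma \ref{nonres}(b) for $B_1$, and put
\[
\tilde\chi=\chi-Y_1\tilde\eta+L_k^{-1}P_1\mathbf s .
\]
Then $\|\tilde\chi-\chi\|_4\le C\rho$. By \eqref{chi} and \eqref{wave},
\[
\dot{\tilde\chi}=L_k\tilde\chi+\Pi(b\,\pa\tilde\chi)+O(|\tilde x|+\cE+N^2),
\]
with the error in $H^3$. Suppose that $\|\chi(s)\|_3\le\theta^{1/2}/s$ on $[t,T_k']$. Then $N^2\le C\theta/s^2$ there, and \eqref{enest}, \eqref{small} and \eqref{xint} give $\|\chi(t)\|_3\le C\bar\rho(t)$. This improves on the assumption, so the bound holds down to $S_k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{exist}]
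We define the image $(\hat\beta_k,\hat n_k)$ of our element of $\cK$. Put
\[
\hat n_k=\begin{cases}
w(q_k)-\Lambda x&\text{on }[T_0,S_k),\\
\langle w_k(q_k+r_k\,\cdot)\rangle_{\zeta_k}-\Lambda x-\phi(p)-a_k&\text{on }[S_k,T_k].
\end{cases}
\]
On $[S_k,T_k]$ let $\hat\beta_k=M_k\one_{q_k+r_kD_{\zeta_k}}$. By \eqref{centre}, \eqref{shape} and the discussion of \eqref{patch}, this patch is transported by
\begin{equation}\label{field}
w_k+K[\hat\beta_k]+n_k-\hat n_k .
\end{equation}
Extend it to $t\ge T_k$ by the flow of $w$. Extend it backward to $[T_0,S_k]$ by the flow of $w+n_k-\hat n_k$, a field of which $q_k$ is a trajectory.

We check that the image lies in $\cK$, beginning with (K5). On $[T_0,S_k]$, \eqref{wbd} gives
\[
|\hat n_k|\le C|x|^2+C\rho+|h(q_k)| .
\]
For $t\le T_{k-1}+1/c_\kappa$ we have $|h|\le Cr_1\le\kappa^2f_k$. At later times the vortices with $j<k$ lie in $\{\re y\le p-1\}$ and contribute $O(\rho)$ to $h(q_k)$, by \eqref{small}. The others contribute $O(r_k)=O(\rho)$. With \eqref{xbd} we obtain $|\hat n_k|\le C\kappa^2f_k+C\rho$, which is within the required bound.

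For the interval $[S_k,T_k]$, recall that $D_\zeta$ has its center of mass at $0$. Taylor's formula gives
\[
\langle f(q+r\,\cdot)\rangle_\zeta=f(q)+r^2H_r(f,q,\zeta),
\]
with $H_r$ Lipschitz on the bounded sets considered, uniformly in $r$. In particular $a_k=r_k^2H_{r_k}(w_*,p,\zeta_k^*)$. With $N$ as in the proof of Lemma \ref{intact}, we deduce
\[
|\hat n_k|\le C(|x|^2+\rho|x|+r_k^2N)\le CN^2\le C\kappa^2g_k+C\theta^{4/3}/t^2 .
\]
This completes (K5).

Condition (K3) follows from \eqref{xbd}. At time $S_k$ the patch lies within $2r_k\le\tau_{k-1}$ of $q_k$, so (K2) follows from \eqref{xbd} and from $(*)$ with index $k-1$. At time $T_k$ the patch lies in the interior of the region described in (K4). In that region $|y|\le3t$, so \eqref{wbd} gives $|w-w_*|\le C\theta^{3/4}+Cr_1\le c_\kappa$. By Lemma \ref{stag}, $\re w\le-c_\kappa$ and $|w|\le2$ there, and (K4) follows. In all three stages the patch moves with a divergence-free field of modulus at most $3$ on its support, which gives (K1).

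The map is continuous. Indeed, along a convergent sequence in $\cK$, the fields $K[\beta]$ converge locally uniformly, by equicontinuity and \eqref{wbd}. By Lemma \ref{pair}, $w$ converges locally uniformly and $w_k$ converges in $\cH$. Then $q_k$ converges uniformly, $\zeta_k$ converges uniformly in $X^2$, and $\hat n_k$ converges uniformly. The flows converge because the fields share an Osgood modulus; on $[T_0,S_k]$ this is applied in the variable $y-q_k(t)$.

By the Schauder--Tychonoff theorem there is a fixed point. For it the drifts $n_k-\hat n_k$ vanish. Thus $\beta_k$ is transported by $w$, except possibly on $[S_k,T_k]$, where the field \eqref{field} differs from $w$ by $O(r_{k+1})\le\tau_k$.

Let $j>k$. At time $T_k$ the support of $\beta_j$ lies in $\overline B(p,\kappa/2)$, and that of $\beta_k$ lies in $\{\re y\le p-\kappa+2r_k\}$. Their distance exceeds $\kappa/4$. By $(*)$, it exceeds $\tau_k$ throughout $[T_0,T_k]$. Since $K[\beta_j]$ is harmonic off $\supp\beta_j$, the mean value property gives $K[\beta_j]*\varphi_k=K[\beta_j]$ on $\supp\beta_k$. So the field \eqref{field} equals $w$ on $\supp\beta_k$, and every $\beta_k$ is transported by $w$ for all $t\ge T_0$.

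The supports of the $\beta_k$ are disjoint at time $T_0$, hence at all times, and so $\beta\le2M_0$. This gives (a). Property (b) follows from (K2)--(K4), and (c) follows from Lemma \ref{pair}, \eqref{small} and \eqref{wbd}.
\end{proof}

\section{Confinement for vorticity of arbitrary sign}

We now consider arbitrary data. The flow may take place in the plane or in the exterior of a smooth Jordan curve, with any circulation around the curve and with velocity vanishing at infinity. In both cases vorticity is transported by an area-preserving flow, and
\begin{equation}\label{vel}
|u(x,s)|\le C\int\frac{|\omega(y,s)|}{|x-y|}\,dy+\frac C{1+|x|} .
\end{equation}
For an exterior domain this follows from the Biot--Savart law in \cite{ILN07}. Its kernel is bounded by
\[
C|T(x)-T(y)|^{-1}+C|T(x)-T(y)^*|^{-1},
\]
where $T$ is the bi-Lipschitz conformal map onto the exterior of the unit disk and $z^*=z/|z|^2$. The second term and the harmonic part of the velocity give bounded contributions which are $O(1/|x|)$ at infinity. In this section the constants depend on the domain and the data.

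\begin{theorem}\label{area}
Let $\omega_0$ be bounded and compactly supported, and let $\Sigma(t)=\bigcup_{0\le s\le t}\supp\omega(\cdot,s)$. For $t\ge4$ and $\sqrt t\le h\le t/2$,
\[
\bigl|\{x:\dist(x,\Sigma(t))\le h\}\bigr|\le\frac{Ct^2}{\log(t/h)} .
\]
In particular, the support of every weak limit point of $\widetilde\omega(\cdot,t)$, as $t\to\infty$, has Lebesgue measure zero.
\end{theorem}

By \eqref{BS}, an isolated packet of mass $m$ has speed $O(\sqrt m)$. This corresponds to the critical exponent of branched transport in the plane, at which Lebesgue measure cannot be irrigated from a point, see \cite{DS}. That analogy suggested the proof below.

\begin{proof}
Call the set in question $A$. The velocity is bounded, so $A\subset B(0,C_1t)$. We may therefore assume that $t/h$ is large. Since $h\ge t/h$, we may also assume that $\supp\omega_0\subset B(0,h)$.

Fix $\rho\in[h,t]$. Consider the squares $Q$ of a grid of side $\rho$ which meet $B(0,C_1t)$. There are $O(t^2/\rho^2)$ of them. Let $m_Q$ be the integral of $|\omega_0|$ over the initial points whose trajectories meet $Q$ during $[0,t]$. Put
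\[
v_Q=\frac\rho t+\sum_{Q'\subset5Q}\sqrt{m_{Q'}},
\]
where $nQ$ is the concentric square of side $n\rho$. Call $Q$ central if $3Q$ meets $B(0,\rho)$. If $Q$ is not central, then \eqref{vel}, \eqref{BS} and the inequality $1/\rho\le\rho/t$ give
\begin{equation}\label{speed}
|u|\le Cv_Q\qquad\text{on }3Q\times[0,t].
\end{equation}
A trajectory from $\supp\omega_0$ which meets such a square therefore spends a time at least $c\rho/v_Q$ in $3Q$. The squares $3Q$ have bounded overlap. Summing over the squares and integrating against $|\omega_0|$, we find
\[
\sum_Q\frac{m_Q}{v_Q}\le\frac{Ct}\rho .
\]
We have included the central squares, of which there are $O(1)$, each contributing at most $\sqrt{m_Q}\le C$.

Let $S=\sum\sqrt{m_Q}$. Then $\sum v_Q\le25S+Ct/\rho$, and the Cauchy--Schwarz inequality gives $S^2\le(Ct/\rho)(25S+Ct/\rho)$. Hence $S\le Ct/\rho$ and $\sum v_Q\le Ct/\rho$. Writing $v_\rho(x)=v_Q$ for $x\in Q$, we have proved
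\begin{equation}\label{scale}
\int_{B(0,C_1t)}\frac{v_\rho(x)}\rho\,dx\le Ct .
\end{equation}

We use this at the scales $\rho_j=2^jh$, for $1\le j\le J=\lfloor\frac12\log_2(t/h)\rfloor$. Let $A'=A\setminus B(0,10\sqrt{ht})$ and $x\in A'$. At each of these scales the square containing $x$ is not central. Some trajectory from $\supp\omega_0$ comes within $h$ of $x$ by time $t$, so it crosses all the disjoint annuli $\{\rho_j/2<|y-x|<\rho_j\}$. By \eqref{speed}, $\sum_j\rho_j/v_{\rho_j}(x)\le Ct$. The Cauchy--Schwarz inequality now yields
\[
J^2\le Ct\sum_{j=1}^J\frac{v_{\rho_j}(x)}{\rho_j}.
\]
Integrating over $A'$ and using \eqref{scale}, we get $|A'|\le Ct^2/J$. The rest of $A$ has area at most $Cht$, and the estimate follows.

Finally, let $\widetilde\omega(\cdot,t_n)\rightharpoonup\mu$ with $t_n\to\infty$, and fix $0<\tau<1/2$. For large $n$, the compact set $\supp\mu$ lies within distance $\tau$ of $\Sigma(t_n)/t_n$. Taking $h=\tau t_n$ gives $|\supp\mu|\le C/\log(1/\tau)$, and we let $\tau\to0$.
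\end{proof}

We end with two questions that Theorem \ref{main} does not settle. Its initial vorticity is a countable sum of patches, and we do not know whether a smooth example exists. Its mechanism also depends on the freedom of the pair to turn, so it does not decide whether $\widetilde\omega$ always converges for nonnegative vorticity in a half-plane, the setting of \cite{ILN03b}.

\begin{thebibliography}{99}

\bibitem{AJY} K. Abe, I.-J. Jeong and Y. Yao, \emph{Stability for multiple Lamb dipoles}, arXiv:2507.16474.

\bibitem{BHM} M. Berti, Z. Hassainia and N. Masmoudi, \emph{Time quasi-periodic vortex patches of Euler equation in the plane}, Invent. Math. 233 (2023), 1279--1391.

\bibitem{BLL} G.R. Burton, H.J. Nussenzveig Lopes and M.C. Lopes Filho, \emph{Nonlinear stability for steady vortex pairs}, Comm. Math. Phys. 324 (2013), 445--463.

\bibitem{CFW} D. Cao, J. Fan and G. Wang, \emph{An improved bound on the support diameter of nonnegative planar Euler vorticity}, arXiv:2609.16869.

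\bibitem{CJY} K. Choi, I.-J. Jeong and Y. Yao, \emph{Stability of vortex quadrupoles with odd-odd symmetry}, arXiv:2409.19822.

\bibitem{DPMP} J. D\'avila, M. del Pino, M. Musso and S. Parmeshwar, \emph{Global in time vortex configurations for the 2D Euler equations}, arXiv:2310.07238.

\bibitem{DS} G. Devillanova and S. Solimini, \emph{On the dimension of an irrigable measure}, Rend. Semin. Mat. Univ. Padova 117 (2007), 1--49.

\bibitem{FGL} J. Fan, D. Guo and X. Luo, \emph{Large diameter growth for vortex patches}, arXiv:2611.23059.

\bibitem{FHM} L. Franzoi, T. Hmidi and R. Montalto, \emph{Time-periodic vortices near translating symmetric dipole patches}, arXiv:2607.07613.

\bibitem{HM} T. Hmidi and J. Mateu, \emph{Existence of corotating and counter-rotating vortex pairs for active scalar equations}, Comm. Math. Phys. 350 (2017), 699--747.

\bibitem{ILN03b} D. Iftimie, M.C. Lopes Filho and H.J. Nussenzveig Lopes, \emph{Large time behavior for vortex evolution in the half-plane}, Comm. Math. Phys. 237 (2003), 441--469.

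\bibitem{ILN03c} D. Iftimie, M.C. Lopes Filho and H.J. Nussenzveig Lopes, \emph{On the large-time behavior of two-dimensional vortex dynamics}, Physica D 179 (2003), 153--160.

\bibitem{ILN07} D. Iftimie, M.C. Lopes Filho and H.J. Nussenzveig Lopes, \emph{Confinement of vorticity in two dimensional ideal incompressible exterior flow}, Quart. Appl. Math. 65 (2007), 499--521.

\bibitem{ISG} D. Iftimie, T.C. Sideris and P. Gamblin, \emph{On the evolution of compactly supported planar vorticity}, Comm. Partial Differential Equations 24 (1999), 1709--1730.

\bibitem{Mar} C. Marchioro, \emph{Bounds on the growth of the support of a vortex patch}, Comm. Math. Phys. 164 (1994), 507--524.

\bibitem{MS} D.W. Moore and P.G. Saffman, \emph{Structure of a line vortex in an imposed strain}, in Aircraft Wake Turbulence and Its Detection, Plenum, 1971, 339--354.

\bibitem{WP} Y.H. Wan and M. Pulvirenti, \emph{Nonlinear stability of circular vortex patches}, Comm. Math. Phys. 99 (1985), 435--450.

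\bibitem{Y} V.I. Yudovich, \emph{Non-stationary flows of an ideal incompressible fluid}, Zh. Vychisl. Mat. i Mat. Fiz. 3 (1963), 1032--1066.

\end{thebibliography}
\end{document}
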